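\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\tb}{\operatorname{tb}}
\newcommand{\cL}{\mathcal L}

\title{Non-thickenable tori and boundary slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every non-trivial knot in the three-sphere, the obstructions to thickening a convex neighborhood are shown to come from essential surfaces. Consider the tight contact structures without Giroux torsion on the knot exterior whose dividing set cannot be shortened by a bypass. With finitely many exceptions, the dividing set of such a structure meets the boundary of an essential surface $F$, taken from a finite list, in exactly $-2\chi(F)$ points. In particular, the slopes of non-thickenable tori accumulate only at boundary slopes. The method is applied to the simplification of rectangular diagrams of links and to tight contact structures on Dehn surgeries.
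\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to relate the contact topology of a knot exterior to the essential surfaces that the exterior contains.

Recall that the boundary of a convex solid torus in a tight contact three-manifold carries a family of parallel curves called the dividing set. To \emph{thicken} the solid torus is to enlarge it so that the slope of these curves changes. For instance, a Legendrian knot destabilizes exactly when its standard neighborhood thickens to one whose slope is larger by one.

Thickening is the central step in many classification results. J.\,Etnyre and K.\,Honda used it to classify Legendrian torus knots and Figure Eight knots~\cite{eh01}. They later found infinitely many neighborhoods of the positive trefoil that do not thicken~\cite{eh05}. The non-thickenable neighborhoods of all positive torus knots were listed by J.\,Etnyre, D.\,LaFountain, and B.\,Tosun~\cite{elt}. By studying thickening, J.\,Conway and H.\,Min classified the tight contact structures on surgeries on the Figure Eight knot, except for three intervals of slopes~\cite{cm}. These works rely on explicit fibrations of the knot exterior. The general finiteness theorems of V.\,Colin, E.\,Giroux, and K.\,Honda~\cite{cgh} apply once the dividing set is fixed, and do not say which dividing sets can obstruct thickening.

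We prove that the answer has the same form for every non-trivial knot. Regard a dividing set as a point of the lattice $H_1(\mathbb T^2)$. Then every convex neighborhood can be enlarged until its dividing set either belongs to a fixed finite set or lies on one of finitely many lines. Each line comes from an essential surface $F$. Its direction is the boundary slope of $F$, and its offset from the origin is $-\chi(F)/|\partial F|$. This holds for the standard contact structure and for all other tight structures without Giroux torsion on the exterior. The families found for torus knots lie on such lines, and for the Figure Eight knot the lines give precisely the three intervals just mentioned.

Our motivation comes from rectangular diagrams. I.\,Dynnikov proved that any diagram of the unknot simplifies monotonically~\cite{dyn}. I.\,Dynnikov and M.\,Prasolov showed that a diagram admits a simplification if and only if one of two associated Legendrian links destabilizes~\cite{dp}. M.\,Chernavskikh and I.\,Dynnikov~\cite{cd} suggest that each link type has finitely many non-simplifiable diagrams, and propose to approach this by generalizing the analysis of~\cite{eh01}. The published cases that we know of rest on explicit Legendrian classifications; see C.-S.\,Hsueh and M.\,Kegel~\cite{hk}. The meridional case of our argument gives this finiteness for every non-split link that has no essential meridional torus. We make no claim about links that have one.

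The proof starts from the contact triangulations of~\cite{cgh}. The ideas of minimizing the twisting of the edges and of turning parallel dividing arcs into a Legendrian fibration are taken from there. We let the dividing set on the boundary grow, rescale, and obtain a measured lamination in the limit, as T.\,Li does for Heegaard surfaces~\cite{li1,li2}. Two difficulties then arise. The lamination might miss the boundary, in which case we shorten the triangulation by a diffeomorphism. It might also be compressible, in which case we produce a bypass. The proof is by compactness and gives no explicit bounds.

The results are stated in Section~\ref{results-sec} and illustrated in Section~\ref{examp-sec}. In Sections~\ref{fibered-sec} and~\ref{normal-sec} we put contact structures in a normal form. The limit lamination is constructed in Section~\ref{limit-sec}, and a line field on its leaves in Section~\ref{wind-sec}. Sections~\ref{closed-sec} and~\ref{incomp-sec} deal with the two difficulties. The main theorem is proved in Section~\ref{proof-sec}, and the applications in Section~\ref{appl-sec}.

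\section{Dividing sets and essential surfaces}\label{results-sec}

Throughout, $L\subset\mathbb S^3$ is a non-split link and $M$ is its exterior, which is irreducible. Contact structures are positive and cooriented. We use convex surface theory as presented in~\cite{giroux91,honda}.

On each component of $\partial M$ we take the standard meridian $\mu$ and longitude $\lambda$, and put $\det(\mu,\lambda)=1$. The class $p\mu+q\lambda$ has \emph{slope} $p/q$ and \emph{norm} $|p|+|q|$.

\begin{defi}
A contact structure on $M$ is \emph{admissible} if it is tight, has convex boundary, and has no Giroux torsion. The last condition means that $\mathbb T^2\times[0;2\pi]$ with the form $\cos\theta\,dx+\sin\theta\,dy$ does not embed in it. Two admissible structures are \emph{isomorphic} if, up to invariant collars, they are related by a diffeomorphism of $M$ whose restriction to $\partial M$ is isotopic to the identity.
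\end{defi}

The complement of any convex tubular neighborhood of $L$ in the standard contact sphere is admissible.

The dividing set $\Gamma$ on a boundary torus consists of $2k$ parallel essential curves. We denote by $\gamma$ the homology class of $k$ of them oriented coherently. It is defined up to sign, and we write $\|\Gamma\|$ for its norm.

\begin{defi}
An admissible structure is \emph{reduced} if no bypass attached to $\partial M$ from the inside of $M$ decreases $\|\Gamma\|$.
\end{defi}

Cutting off a bypass layer enlarges the neighborhood of $L$, so any admissible structure becomes reduced after finitely many enlargements. In particular, the slope of a non-thickenable solid torus is the slope of a reduced structure.

\begin{defi}
By an \emph{essential surface} we mean a connected orientable properly embedded surface in $M$ with non-empty boundary that is incompressible, boundary incompressible, and not boundary parallel. An \emph{essential meridional torus} is a torus in $\mathbb S^3$ transverse to $L$ whose intersection with $M$ is an essential surface.
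\end{defi}

Here is our main result.

\begin{theo}\label{main-thm}
Let $M$ be the exterior of a non-trivial knot. There are finitely many essential surfaces $F_1,\ldots,F_m\subset M$ such that, for all but finitely many isomorphism classes of reduced admissible structures on $M$, we have
\begin{equation}\label{line-eq}
\det(\gamma,c_i)=-\frac{\chi(F_i)}{|\partial F_i|}
\end{equation}
for some $i$. Here $c_i$ is the class of a boundary component of $F_i$, and the signs of $\gamma$ and $c_i$ are chosen to make their scalar product in the basis $\mu,\lambda$ positive. In particular, the geometric intersection number of $\Gamma$ and $\partial F_i$ equals $-2\chi(F_i)$.
\end{theo}

\begin{coro}\label{slopes-cor}
The slopes of non-thickenable neighborhoods of a non-trivial knot have finitely many accumulation points in $\mathbb R\cup\{\infty\}$. Each of them is the boundary slope of an essential surface and is approached only from above, which for $\infty$ means that the slopes tend to $-\infty$. For a hyperbolic knot, the number of dividing curves of a reduced structure is bounded.
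\end{coro}

A rectangular diagram is \emph{non-simplifiable} if no sequence of exchange moves makes a destabilization possible.

\begin{theo}\label{link-thm}
A non-split link with no essential meridional torus has finitely many non-destabilizable Legendrian representatives up to Legendrian isotopy, and finitely many combinatorial types of non-simplifiable rectangular diagrams.
\end{theo}

\begin{theo}\label{surgery-thm}
Let $K$ be a non-trivial knot that is not a satellite, and let $U\subset\mathbb R\cup\{\infty\}$ be a neighborhood of the boundary slopes of $F_1,\ldots,F_m$. There is a finite list of contact structures on $M$ such that, for every $p/q\notin U$, each tight contact structure on the $p/q$-surgery on $K$ is the union of a member of the list and a tight solid torus. Up to contactomorphism, there are at most $C(|p|+|q|)$ such structures, where $C$ depends only on $K$ and $U$.
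\end{theo}

\section{Examples}\label{examp-sec}

\begin{exam}
A positive torus knot of genus $g$ has non-thickenable neighborhoods with $\gamma=(2g-1)\mu+k\lambda$ for all large $k$, see~\cite{elt}. They satisfy~\eqref{line-eq} with the minimal Seifert surface as $F_i$. So the lines cannot be omitted from Theorem~\ref{main-thm}. The equation also accounts for the number $2\gcd(k,2g-1)$ of dividing curves.
\end{exam}

\begin{exam}
The essential surfaces of the Figure Eight knot are the fiber and two twice-punctured tori of slopes $\pm4$, see~\cite{ht}. For each of them $-\chi(F)/|\partial F|=1$. Hence, with finitely many exceptions, a reduced structure has two dividing curves of slope $-4+1/k$, $1/k$, or $4+1/k$. The intervals of surgery coefficients left out in~\cite{cm} are $[-4;-3)$, $[0;1)$, and $[4;5)$.
\end{exam}

\begin{exam}
A knot is \emph{small} if its exterior contains no closed essential surface. The meridian of a small knot is not a boundary slope~\cite[Theorem~2.0.3]{cgls}, so Theorem~\ref{link-thm} applies. This covers 1958 of the 2977 prime knots with at most twelve crossings~\cite{bct}.

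The theorem also applies to iterated cables of small knots. Indeed, an essential surface with meridional boundary in the exterior of a cable can be made horizontal in the cable space. It then meets the companion torus in meridians, and yields such a surface for the companion.
\end{exam}

\section{Fibered regions}\label{fibered-sec}

Our local model is $\mathbb R^2\times\mathbb R$ with the contact form
\begin{equation}\label{form-eq}
\cos\theta\,dx+\sin\theta\,dy.
\end{equation}
The lines $(x,y)=\mathrm{const}$ are Legendrian, and we call them \emph{fibers}. The \emph{length} of a fiber segment is the increment of $\theta$ divided by $2\pi$. A point of a fiber represents a cooriented line in the tangent plane at $(x,y)$, so diffeomorphisms of the plane lift to contactomorphisms. A \emph{fibered region} is a set covered by such charts with fiber-preserving transition maps.

A surface made of fiber segments is called \emph{vertical}. On a vertical surface over a curve, the lines tangent to the curve form Legendrian curves called \emph{divides}, and the lines normal to it form the dividing set. Relative to the surface, a divide has twisting number $0$, and a fiber segment of length $k$ has twisting number $-k$. By a \emph{ruled strip of length $k$} we mean the part of a vertical surface over an arc between two divides that are at distance $k$ along the fibers.

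A surface transverse to the fibers inherits a cooriented line field without singularities. Let $c$ be a simple closed curve on such a surface, with one side declared inner. Identify a collar of $c$ with a round annulus in the plane, the inner side facing the origin, and let $s$ be the polar angle. The \emph{winding number} $d=d(c)$ is defined by requiring that
\begin{equation}\label{t-eq}
t=\theta-(1-d)s
\end{equation}
be single-valued. It changes sign when the other side is declared inner. By the Poincar\'e--Hopf theorem, the Euler characteristic of a compact surface carrying the line field is the sum of the winding numbers of its boundary curves, the surface being on the inner side. In particular, $d=1$ if and only if the field extends over a disc glued to the inner side. The divides over $c$ are closed if $d=0$. Otherwise they are helices that rise by $|d|$ in each turn.

We allow Legendrian curves to have corners. The invariant $\tb$ is defined by a push-off transverse to the contact planes, and smoothing a corner changes twisting numbers by a bounded amount. We use the imbalance principle~\cite[Section~3.4]{honda} in the following form.

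\begin{lemm}\label{imbalance-lem}
Let $\Delta$ be a disc in a tight contact manifold bounded by Legendrian arcs $a$ and $b$, where $a$ is smooth. Suppose that the twisting number of $b$ relative to $\Delta$ exceeds that of $a$ by a sufficiently large amount, depending only on the number of corners. Then there is a bypass along $a$ in any neighborhood of $\Delta$.
\end{lemm}

To obtain it, one stabilizes $b$ until its twisting is negative, makes $\Delta$ convex, and counts the endpoints of the dividing arcs. Recall that a bypass along $a$ allows one to isotope $a$ to a Legendrian arc whose twisting number is larger by one.

\section{Normalizing a contact structure}\label{normal-sec}

From here to the end of Section~\ref{incomp-sec} we fix a sequence $\xi_n$ of admissible structures on $M$, with dividing sets $\Gamma_n$. We pass to subsequences without further notice, and the symbols $O$ and $o$ refer to $n\to\infty$. We assume that each boundary torus is of one of two kinds.
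\begin{itemize}
\item On a \emph{steady} torus, the isotopy class of $\Gamma_n$ is constant.
\item On a \emph{growing} torus, $\|\Gamma_n\|\to\infty$, the slopes converge in $\mathbb R\cup\{\infty\}$, and no bypass decreases $\|\Gamma_n\|$.
\end{itemize}

Triangulate $M$ so that each boundary torus is a flat grid of parallelograms cut by parallel diagonals. On a growing torus, we choose the three edge directions different from the limit slope. A closed geodesic made of boundary edges is called a \emph{grid line}.

Let $V$ be a union of small balls and half-balls around the vertices. Let $U_e$ be a thin tube or half-tube around the rest of an edge $e$, with coordinates $(x,y,z)$ in which $e$ is the $z$-axis and the faces are radial half-planes. Let $D_f$ be the part of a face $f$ outside $V$ and the tubes.

We fix a contact structure $\xi_0$ near $V$ with the following properties. Near the ends of the tubes it is given by~\eqref{form-eq}, with $\theta$ a function of $z$. For an interior face $f$, the arcs $\partial D_f\cap\partial V$ are Legendrian and have standard collars in $D_f$. Each ball of $V$ embeds in the standard contact $\mathbb R^3$. Each half-ball embeds in an invariant one-sided neighborhood of a disc whose characteristic foliation has a source at the vertex, the boundary edges being leaves. Such a $\xi_0$ exists because a $C^0$-small isotopy makes any framed arc Legendrian with negative twisting.

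\begin{defi}
We say that $\xi_n$ is \emph{adapted} if the following holds:
\begin{enumerate}
\item $\xi_n=\xi_0$ near $V$;
\item near each $U_e$ it is given by~\eqref{form-eq}, with $\theta$ a monotone function of $z$;
\item $\Gamma_n$ misses $V$; on a steady torus it does not depend on $n$, and on a growing one it becomes straight after an isotopy preserving the triangulation.
\end{enumerate}
We then denote by $w_n(e)>0$ the length of the core of $U_e$.
\end{defi}

For large $n$, the structure $\xi_n$ is isomorphic to an adapted one. Indeed, draw $\Gamma_n$ so that it meets all boundary edges and the negative annuli miss the vertices. On a growing torus this can be done with straight curves, by making the negative annuli thin. Giroux's flexibility theorem then gives (1) and (2) along $\partial M$. Next, place the interior balls in Darboux charts, make the interior edges Legendrian relative to their ends, and stabilize them until their twisting is negative. The Legendrian neighborhood theorem gives (2) on thinner tubes. The contact contraction $(x,y)\mapsto(\delta x,\delta y)$, cut off near the ends of the tubes, allows us to keep their radii fixed.

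Each $w_n(e)$ lies in a fixed coset of $\mathbb Z$. So we can, and do, choose the adapted structure in the isomorphism class of $\xi_n$ to minimize
$$N_n=\sum_e w_n(e).$$

\begin{lemm}\label{nobypass-lem}
An interior edge with $w_n(e)>1$ has no bypass disjoint from $V$ and from the rest of the $1$-skeleton. For large $n$, there is no bypass along a grid line of a growing torus.
\end{lemm}

\begin{proof}
The first claim follows from the minimality of $N_n$. For the second we use the description of bypass attachments to a torus in~\cite{honda}. If there are more than two dividing curves, such a bypass removes two of them. If there are two, it replaces their slope by the Farey neighbor that is closest, on a prescribed side, to the slope of the grid line. When $\|\Gamma_n\|$ exceeds the norm of the grid line, this neighbor is one of the two Farey parents. In both cases the norm decreases.
\end{proof}

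Make each interior $D_f$ convex, keeping a collar of its boundary fixed. By tightness its dividing set consists of arcs, and only $O(1)$ of them end on $\partial V$. An arc with both ends on the side parallel to an edge $e$ encloses an innermost one. The latter, prolonged radially, gives a bypass along $e$, unless it lies next to an end of that side. By Lemma~\ref{nobypass-lem} there are thus only $O(1)$ arcs with both ends on one side. So, apart from $O(1)$ arcs, the dividing set of $D_f$ forms three bands of parallel arcs, one at each corner. This is also true for boundary faces, by~(3).

By the flexibility theorem we make each band a ruled strip that continues the radial strips in the two tubes. The characteristic foliation determines the germ of a contact structure. Hence a neighborhood of the band, which we call a \emph{slab}, is given by~\eqref{form-eq} in coordinates that differ from those of the tubes by an isometry of the plane and a change $\theta\mapsto\pm\theta+\mathrm{const}$. Squeezing the plane in the direction normal to the face, we may take the width of the slabs to be independent of $n$.

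The tubes and slabs form a fibered region $\mathcal N_n$. The band at a vertex $v$ joins points of two edges whose distances from $v$ agree up to $O(1)$. We will not need to know $\xi_n$ outside $\mathcal N_n$.

\begin{lemm}\label{shortcut-lem}
Let $R\subset\mathcal N_n$ be a ruled strip of length $k$ with vertical sides $a$ and $a'$, where $a$ lies on an edge $e$ and $R\setminus a$ lies in the interior of $M$. Let $u\supset a'$ be a Legendrian unknot with $O(1)$ corners, bounding a disc in the interior of $M$ that meets $R$ only in $a'$. If $e$ is an interior edge, suppose also that the disc and $R\setminus a$ miss $V$ and the $1$-skeleton. Then
$$\tb(u)\leqslant-2k+O(1).$$
\end{lemm}

\begin{proof}
For bounded $k$ this follows from tightness. Otherwise, $e$ is interior or lies on a growing torus. The union of $R$ and the disc is a disc bounded by $a$ and another Legendrian arc $b$. Their twisting numbers are $-k$ and $\tb(u)+k+O(1)$. Now apply Lemmas~\ref{imbalance-lem} and~\ref{nobypass-lem}.
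\end{proof}

\section{The limit lamination}\label{limit-sec}

Assume from now on that $N=N_n\to\infty$, and put $x_e=\lim w_n(e)/N_n$. The length of the band at the corner $v$ of a face $vab$, divided by $N$, tends to
$$m_{ab}=\tfrac12(x_{va}+x_{vb}-x_{ab}).$$

\begin{lemm}
In each tetrahedron, the two largest of the three sums of the $x_e$ over pairs of opposite edges are equal.
\end{lemm}

\begin{proof}
Suppose that in a tetrahedron $vabc$ the sum $x_{ab}+x_{vc}$ is strictly the largest. Then $m_{ab}<\min(m_{ac},m_{bc})$. Choose $s$ strictly between these two numbers.

Start on the edge $va$ at distance $sN$ from $v$, and follow the bands at $v$ in the faces $vac$ and $vcb$ to the edge $vb$. Since $s>m_{ab}$, both ends of this path continue through the face $vab$ to the edge $ab$. They arrive at points whose distance is $k=2(s-m_{ab})N+o(N)$.

Realize the path by a divide on the boundary of the ball obtained from the tetrahedron by removing $V$, the tubes, and the slabs. Close it by a fiber segment $a'$ on the tube around $ab$. We obtain a simple closed curve $u$ on a sphere, with $\tb(u)=-k+O(1)$. This contradicts Lemma~\ref{shortcut-lem}, applied to the radial strip from $ab$ to $a'$.
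\end{proof}

The lemma says that the limit weights of the bands come from non-negative weights on normal triangles and on at most one type of normal quadrilateral in each tetrahedron. These weights satisfy the matching equations. So they define a non-empty normal measured lamination $\cL$ in $M$, whose measure on an edge $e$ is $x_e$. It misses the steady tori.

We think of a normal surface as being made of \emph{plates} in the tubes, \emph{strips} in the slabs, and \emph{caps}, which are the remaining parts of the normal discs. A \emph{pattern} is a compact connected two-sided surface $S$ made of such pieces, considered up to normal isotopy. Its \emph{size} is the number of pieces, and distances are also counted in pieces. We write $S^\circ$ for $S$ with the caps removed. Any curve in $S$ can be pushed into $S^\circ$. The \emph{position} of a plate is its distance, in the transverse measure, from an end of its edge.

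\begin{lemm}\label{thick-lem}
Suppose that disjoint copies of a pattern $S$ occur in $\cL$ at all positions in an interval of length $\ell>0$. Then, for large $n$, there is an embedded product $S\times[0;1]$ whose levels are normally isotopic to $S$, such that:
\begin{enumerate}
\item the segments $\{q\}\times[0;1]$, $q\in S^\circ$, are fiber segments of $\mathcal N_n$ of length $\ell N+o(N)$;
\item along any fixed path in a level of $S^\circ\times[0;1]$ the angle $\theta$ varies by $o(N)$.
\end{enumerate}
\end{lemm}

\begin{proof}
The constants in the transition maps of $\mathcal N_n$, divided by $2\pi N$, converge to those that define $\cL$. In each plate and strip of $S$, take the interval of positions multiplied by $N$ and shortened by $o(N)$. Adjacent intervals disagree by $o(N)$, which we absorb by tilting the levels along the strips. The product extends over the caps.
\end{proof}

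We call this product a \emph{thick copy} of $S$.

By a theorem of J.\,Morgan and P.\,Shalen~\cite[Chapter~I, Theorem~3.2]{ms}, applied to the double of $M$, the lamination $\cL$ is a finite disjoint union of families of compact leaves and of exceptional minimal laminations. We split $\cL$ along its one-sided leaves. Then we fix a sublamination $\cL_0$ that is either a compact leaf from one of the families, or one of the exceptional minimal pieces. Every leaf of $\cL_0$ is dense in $\cL_0$, and every pattern that occurs in $\cL_0$ has a thick copy.

\begin{lemm}\label{approx-lem}
There are normal surfaces $\Sigma_j$ with even normal coordinates and with the same types of normal discs as $\cL_0$, such that the following holds.
\begin{enumerate}
\item For any $r$ and all large $j$, the same patterns of size at most $r$ occur in $\Sigma_j$ and in $\cL_0$.
\item For any pattern $S$ of $\cL_0$ there is $r$ such that, for large $j$, every point of $\Sigma_j$ is within distance $r$ of a copy of $S$.
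\end{enumerate}
\end{lemm}

\begin{proof}
Let $y_0$ be the vector of normal coordinates of $\cL_0$, and let $\mathcal C$ be the smallest rational subspace containing $y_0$. Choose even integral vectors $y_j\in\mathcal C$ whose directions converge to that of $y_0$. A rational linear form either vanishes on $\mathcal C$, or has the same non-zero sign at $y_0$ and at $y_j$ for large $j$. In particular, for large $j$ the vector $y_j$ defines a normal surface $\Sigma_j$ with the required disc types.

Give one plate of a pattern a position $s$. The positions of the other plates are then $\pm s+f(y)$, where $y$ is the vector of normal coordinates and the $f$ are integral linear forms. The pattern occurs at $s$ when these positions close up, lie in the prescribed bands and disc families, and come in the prescribed order. Eliminating $s$, we see that occurrence is equivalent to a finite system of rational linear equations and strict inequalities in $y$. There are finitely many patterns of size at most $r$, so~(1) follows.

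By minimality and compactness, there is $r$ such that every ball of radius $r$ in a leaf of $\cL_0$ contains a copy of $S$. So (2) follows from~(1).
\end{proof}

\section{Winding numbers}\label{wind-sec}

Any normal surface $\Sigma$ whose disc types occur in $\cL$ can be mapped, with its caps removed, to $\mathcal N_n$ transversely to the fibers. Since the fibers are intervals, the resulting line field is unique up to homotopy. So each curve $c\subset\Sigma^\circ$ with a chosen inner side has a winding number $d_n(c)$. The same applies to patterns. The next lemma is the key to the proof.

\begin{lemm}\label{key-lem}
Let $S$ be a pattern of $\cL$. Let $c\subset S^\circ$ be a simple closed curve in the interior of $M$, and let $\sigma\subset S^\circ$ be an arc that joins $c$ to a point of an edge $e$ and is otherwise disjoint from $c$ and the $1$-skeleton. Declare the side of $c$ opposite to $\sigma$ inner. Suppose that $c$ bounds a disc $D$ in the interior of $M$ that either lies in $S$ on the inner side, or meets $S$ only in $c$. If $e$ is an interior edge, suppose also that $D$ misses $V$ and the $1$-skeleton. Then $d_n(c)=1$ for large $n$.
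\end{lemm}

\begin{proof}
Put $d=d_n(c)$. By Lemma~\ref{thick-lem} we have $d=o(N)$. If $d=0$, then a divide over $c$ is a Legendrian unknot with $\tb=0$, which contradicts tightness.

Let $A$ be the collar of $c$ on the side of $\sigma$. A thick copy of $A\cup\sigma$ is a regular product neighborhood of it, so it extends over $D$. We get a solid cylinder $Z=(D\cup A)\times[0;1]$ whose outer part $A\times[0;1]$ is fibered. Identify $A$ with the annulus $1\leqslant\rho\leqslant2$ in polar coordinates $(\rho,s)$ so that $\sigma$ leaves it along the ray $s=0$. Use the function~\eqref{t-eq}, shifted by a multiple of $2\pi$, as the height in $Z$.

There are $\varepsilon>0$ and a multiple $k\geqslant\varepsilon N$ of $|d|$ such that the thick copy contains all heights $-\pi\leqslant t\leqslant2\pi k+\pi$ over $A$, together with the corresponding ruled strip over $\sigma$. Consider two Legendrian arcs running from $t=0$ to $t=2\pi k$. The first is the fiber over the point $(\rho,s)=(2,0)$. The second is the helix
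$$\rho=1,\qquad\theta=s,\qquad t=d\cdot s.$$
Join their ends over the ray $s=0$, using fiber segments of length $1/4$ and radial divides at the heights $-\pi/2$ and $2\pi k+\pi/2$. We obtain a Legendrian knot $u\subset Z$.

Moving the points of the helix horizontally inside the cylinder $\rho\leqslant1$, we can straighten it without meeting the first arc. Thus $u$ bounds a disc in $Z$. During this isotopy the horizontal vector $(\cos\theta,\sin\theta)$ remains a framing, and it represents the contact framing. As $t$ increases, this vector makes $k$ turns along the fiber and $k/d$ turns along the helix. Each turn in the direction of increasing $\theta$ contributes $-1$. Therefore
$$\tb(u)=-k-k/d+O(1).$$
Lemma~\ref{shortcut-lem}, applied to the strip over $\sigma$, gives $\tb(u)\leqslant-2k+O(1)$. Since $k\to\infty$ and $d$ is an integer, $d=1$ for large $n$.
\end{proof}

\begin{prop}\label{euler-prop}
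For large $n$, the following holds for any connected normal surface $F$ whose disc types occur in $\cL$. The line field extends over the caps of $F$. Each component $c$ of $\partial F$ is essential in $\partial M$ and can be oriented to cross all edges in the same direction as the coherently oriented $\Gamma_n$ does. With these orientations,
\begin{equation}\label{euler-eq}
-\chi(F)=\sum_{c\subset\partial F}\det(\gamma_n,c),
\end{equation}
where $\gamma_n$ refers to the torus containing $c$. In particular, $\chi(F)=0$ if $F$ is closed.
\end{prop}

\begin{proof}
There are finitely many disc types. Apply Lemma~\ref{key-lem} to each of them, taking for $D$ the slightly enlarged cap. This shows that the line field extends, so $\chi(F)=\sum d_n(c)$.

A curve $c\subset\partial F$ lies on a growing torus and consists of normal arcs that occur in the straight multicurve $\Gamma_n$. These arcs inherit consistent orientations from $\Gamma_n$. Hence $c$ crosses each grid line always in the same direction, and so is essential.

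Place $c$ in the vertical surface $\partial M\cap\mathcal N_n$, transversely to the fibers. It crosses $\Gamma_n$ whenever the line field is normal to $c$, and the sign of the crossing is the direction in which the field turns. So $d_n(c)=\pm\det(\gamma_n,c)$, with a universal sign.

To find the sign, consider the standard neighborhood of a Legendrian knot with $\tb<0$, fibered by longitudes. Here $c=\mu$ and $\gamma=|\tb|\,\mu-\lambda$, so $\det(\gamma,c)=1$. The field extends over the meridian disc, which lies outside $M$, so $d(c)=-1$. This gives~\eqref{euler-eq}.
\end{proof}

\section{Unwinding a closed lamination}\label{closed-sec}

\begin{prop}\label{closed-prop}
The lamination $\cL_0$ meets $\partial M$.
\end{prop}

\begin{proof}
Suppose it does not. By Proposition~\ref{euler-prop}, every closed surface made of its disc types is a union of tori, since $\mathbb S^3$ contains no Klein bottle. We will find $\varepsilon>0$ and, for large $n$, a compact surface $P$ and an embedding of $P\times\mathbb S^1$ in the interior of $M\setminus V$ with the following properties.
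\begin{enumerate}
\item The $1$-skeleton meets $P\times\mathbb S^1$ in $O(1)$ arcs $a_i$, which lie in distinct levels $P\times\{y_i\}$. These levels are vertical surfaces in $\mathcal N_n$.
\item There is a diffeomorphism $\varphi$ of $P$, identical near $\partial P$, such that $\varphi(a_i)$ is isotopic in its level, relative to the ends, to an arc $a_i'$ made of $O(1)$ fiber segments and pieces of divides.
\item The total length of the fiber segments in the $a_i'$ is smaller than the total length of the $a_i$ by at least $\varepsilon N$.
\end{enumerate}
The map $\varphi\times\mathrm{id}$ extends by the identity to $M$ and preserves the framings given by the levels. Replace each $a_i$ by $a_i'$, and pull the contact structure back by this map followed by the isotopies in~(2). After at most $O(1)$ stabilizations of the edges, we obtain an adapted structure isomorphic to $\xi_n$ of total length at most $(1-\varepsilon)N+O(1)$. This contradicts the choice of $N$.

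\smallskip\noindent\emph{Case 1}: $\cL_0$ is a torus $T$. Take a thick copy $T\times[0;1]$ and two simple closed curves in $T^\circ$ that generate $H_1(T)$.

Suppose first that both have winding number zero. Then the divides over them are closed. In consecutive layers of the thick copy we can find arbitrarily many disjoint tori that contain, alternately, a divide over the first curve and a divide over the second. Make these tori convex, keeping the divides. Since the divides have zero twisting, the dividing slopes of the tori alternate between the two slopes. So the slope makes arbitrarily many turns. By the classification of tight structures on $\mathbb T^2\times[0;1]$ in~\cite{giroux00,honda}, $\xi_n$ has Giroux torsion, a contradiction.

So one of the curves has winding number $d\ne0$, and $d=o(N)$. Write $T=\mathbb S^1\times\mathbb S^1$, with this curve parallel to the first factor. Arrange that the points of the $1$-skeleton in $T$ have distinct second coordinates $y_i$, and that the circles $\mathbb S^1\times\{y_i\}$ miss the caps. Put $P=\mathbb S^1\times[0;1]$. The divides in the levels $P\times\{y_i\}$ are helices, all rising by $|d|$ per turn in the same direction. Let $a_i'$ follow such a helix for the same number of full turns for each $i$, covering all but $o(N)$ of the height. Then the conditions hold with $\varphi$ a power of the Dehn twist.

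\smallskip\noindent\emph{Case 2}: $\cL_0$ is exceptional. We regard it as a lamination in $\mathbb S^3$ and use two known facts.
\begin{itemize}
\item A closed orientable irreducible three-manifold that contains a measured lamination by planes is the three-torus. This follows from a theorem of D.\,Gabai; see the proof of~\cite[Lemma~3.4]{li2}.
\item In such an irreducible manifold, an exceptional minimal measured lamination has no embedded vanishing cycle if it is fully carried by a branched surface that carries no sphere~\cite[Lemma~4.3]{li1}.
\end{itemize}
So some leaf contains an essential simple closed curve $c$, and no sufficiently close parallel copy of $c$ bounds a disc in its leaf.

Let $S$ be a large pattern around $c$. Since $\cL_0$ has no compact leaves, the interval $I$ of positions of $S$ can be made arbitrarily short by enlarging $S$. Call the copies of $c$ in the copies of $S$ \emph{marked curves}. We choose $S$ so that the marked curves in $\cL_0$ are pairwise disjoint and none bounds a disc in its leaf.

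By Lemma~\ref{approx-lem}, for large $j$ the marked curves in $\Sigma_j$ are disjoint, and every point is within a bounded distance of one. If one of them bounded a disc in $\Sigma_j$, an innermost such disc would have bounded size and would occur in $\cL_0$. So the marked curves are essential, and they cut the tori of $\Sigma_j$ into annuli of bounded size. By Lemma~\ref{approx-lem} again, the same is true of the leaves of $\cL_0$.

These annuli form finitely many parallel families. Their thick copies, together with a thick copy of a collar of $c$, form a circle bundle over a surface $P$, which is a rectangle with bands attached. The bundle is $P\times\mathbb S^1$, for otherwise it would contain a Klein bottle. We choose the product structure on each annulus so that the points of the $1$-skeleton lie on distinct levels, and these levels miss the caps. This gives~(1).

The lamination $\cL_0$ induces on $P$ a minimal measured foliation without closed leaves, with $I$ as a transversal. The $a_i$ are transversals crossing the bands. For a subinterval $I_k\subset I$, the first return map to $I_k$ has a number of intervals of continuity bounded independently of $k$. So the foliation is carried by a graph $\tau_k\subset P$ with one vertex, a bounded number of edges, and weights at most $|I_k|$.

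Up to diffeomorphisms identical near $\partial P$, there are finitely many such graphs. We may therefore assume that $\tau_k=\varphi_k(\tau_1)$, while $|I_k|\to0$. The arc $\varphi_k(a_i)$ crosses $\tau_k$ as many times as $a_i$ crosses $\tau_1$. Hence it is isotopic, relative to its ends, to an arc whose transverse measure tends to zero with $|I_k|$.

Fix $\varphi=\varphi_k$ so that the total measure of these arcs is less than half of that of the $a_i$. Represent them by staircases made of vertical segments and pieces of regular leaves. None of these choices depends on $n$. For large $n$, replace the pieces of leaves by divides, which stay within $o(N)$ of them by Lemma~\ref{thick-lem}. The resulting arcs $a_i'$ satisfy~(2) and~(3).
\end{proof}

\section{Incompressibility}\label{incomp-sec}

In this section `bounded' means bounded independently of $j$. By Proposition~\ref{closed-prop} and Lemma~\ref{approx-lem}, every point of $\Sigma_j$ is within a bounded distance $r$ of a boundary edge. This has the following consequence.
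\begin{itemize}
\item[($*$)] Let $Q$ be a connected subsurface of $\Sigma_j$ whose frontier has bounded length. If $Q$ misses $\partial M$, it has bounded size. If $Q$ meets a boundary edge, then each component of its frontier is joined in $Q$ to a boundary edge by an arc of bounded length.
\end{itemize}
Indeed, the $r$-neighborhood of the frontier has bounded size. If $Q$ is not contained in it, then a path of bounded length leads out of it, to a point whose $r$-neighborhood lies in $Q$.

\begin{lemm}\label{bdry-lem}
No pattern $S$ of $\cL_0$ contains an arc $\beta$ that, together with a segment $\alpha$ of a grid line, bounds a disc meeting $S$ only in $\beta$ and $\partial M$ only in $\alpha$.
\end{lemm}

\begin{proof}
Push $\beta$ into $S^\circ$, and take a thick copy of $S$ with the disc attached to $S\times\{0\}$. Extend the disc through $\beta\times[0;1]$ up to a divide $b$ near $S\times\{1\}$. The new disc is bounded by $b$ and by a segment $a$ of the grid line. This segment contains two fiber segments whose lengths are proportional to $N$. So the twisting number of $a$ tends to $-\infty$, whereas that of $b$ is zero. This contradicts Lemmas~\ref{imbalance-lem} and~\ref{nobypass-lem}.
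\end{proof}

The next argument is a version of the one of W.\,Floyd and U.\,Oertel~\cite{fo}, phrased in terms of the parallelity bundle as in~\cite{lackenby}.

\begin{lemm}\label{bounded-lem}
If infinitely many $\Sigma_j$ are compressible, then infinitely many of them have a compressing disc whose boundary has bounded length.
\end{lemm}

\begin{proof}
Cut $M$ along $\Sigma_j$. Since the normal coordinates are even, each of the resulting components is embedded in $M$. The pieces lying between consecutive plates, consecutive parallel strips, or consecutive parallel caps form an interval bundle. Only a bounded number of pieces are left over, so the frontier of this bundle has bounded size.

Let $J$ be the union of the components of the bundle that meet $\partial M$, and let $Y$ be the closure of the complement of $J$. By~($*$), $Y$ has bounded size. Add to $J$ every component of $Y$ that is a ball missing $\partial M$ and meeting $J$ in a single annulus. The bundle structure extends over these balls.

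The intersection $A=Y\cap J$ consists of vertical annuli and rectangles. Write $\partial_hY$ and $\partial_hJ$ for the parts of the boundaries that lie in $\Sigma_j$. We may assume that the triple $(Y,A,\partial_hY)$, with its cell structure, does not depend on $j$.

Suppose that $\partial_hY$ has a compressing disc in $Y$. Its boundary cannot bound a disc in $\Sigma_j$, because that disc would contain a component of $\partial_hJ$, and every such component meets $\partial M$. So we have a compressing disc of the required kind. We assume from now on that $\partial_hY$ is incompressible in $Y$.

There is no \emph{monogon} in $Y$, that is, no disc bounded by a fiber of $A$ and an arc in $\partial_hY$. Indeed, we could take the same monogon for all $j$. By~($*$), it extends through $J$, by a vertical rectangle of bounded size, to a fiber lying on a boundary edge. For large $j$ the result contradicts Lemmas~\ref{approx-lem} and~\ref{bdry-lem}. There is no monogon in $J$ either. Its boundary would project to a loop in the base that reverses the fibers, and such a loop is not contractible.

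The annuli of $A$ are incompressible in $J$, because the base of the adjacent component also meets $\partial M$ and so is not a disc. They are incompressible in $Y$ too. Otherwise, both boundary circles of such an annulus bound discs in $\partial_hY$. The resulting sphere bounds a ball in $M$, and this ball contains no component of $\Sigma_j$, since all components meet $\partial M$. It is therefore one of the balls that we have added to $J$.

Now let $D$ be a compressing disc for $\Sigma_j$ that meets $A$ minimally. The usual surgeries remove the circles and arcs of $D\cap A$ that are inessential in $A$. An innermost remaining circle would compress an annulus of $A$, and an outermost remaining arc would cut off a monogon. Thus $D$ lies in $Y$ or in $J$. Both are impossible, since $\partial_hY$ and $\partial_hJ$ are incompressible there.
\end{proof}

\begin{prop}\label{essential-prop}
For large $j$, every component of $\Sigma_j$ is an essential surface.
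\end{prop}

\begin{proof}
Suppose that infinitely many $\Sigma_j$ are compressible. By Lemma~\ref{bounded-lem} we may assume that a compressing disc is bounded by a curve $c$ of bounded length. Cut the component containing $c$ along it, and consider the two sides, which may belong to the same piece. At least one side meets $\partial M$. By~($*$), each side that does is joined to a boundary edge by an arc of bounded length. For large $j$, a pattern containing $c$ and these arcs occurs in $\cL_0$, so Lemma~\ref{key-lem} applies to each of the arcs.

If both sides meet $\partial M$, we get $d_n(c)=1$ for both choices of the inner side, which is absurd. Otherwise, $c$ bounds a compact subsurface $Q\subset\Sigma_j$ missing $\partial M$. The line field extends over $Q$ by Proposition~\ref{euler-prop}, so $\chi(Q)=d_n(c)=1$. Then $Q$ is a disc, contrary to the choice of $c$.

Thus $\Sigma_j$ is incompressible for large $j$, and hence so are its components. They are two-sided and have non-empty boundary consisting of essential curves. In an irreducible manifold bounded by tori, such a surface is essential unless it is a boundary parallel annulus.

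Suppose that infinitely many $\Sigma_j$ have such an annulus $F$ as a component. The two terms in~\eqref{euler-eq} are equal, so both vanish. Hence $\partial F$ has the slope of $\Gamma_n$ for all large $n$, and this slope does not depend on $j$. Since $\partial F$ crosses each grid line always in the same direction, it has bounded length. So $F$ has bounded size, and it occurs in $\cL_0$ for large $j$. A segment of a grid line spanning the annulus of $\partial M$ parallel to $F$ now gives a disc that contradicts Lemma~\ref{bdry-lem}.
\end{proof}

\section{Proof of the main result}\label{proof-sec}

We first recover, in our setting, the finiteness theorem of~\cite{cgh}.

\begin{lemm}\label{finite-lem}
There are finitely many isomorphism classes of admissible structures on $M$ with a given dividing set.
\end{lemm}

\begin{proof}
Suppose that $\xi_n$ are pairwise non-isomorphic and all boundary tori are steady. If $N_n\to\infty$, then $\cL$ misses $\partial M$, which contradicts Proposition~\ref{closed-prop}. So we may assume that $N_n$ is bounded. There are then finitely many possibilities for the lengths of the edges and for the dividing sets of the faces. These data determine the structure, by the flexibility theorem and the uniqueness of tight structures on a ball~\cite{eliashberg}.
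\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
There are countably many equations of the form~\eqref{line-eq} coming from essential surfaces. Enumerate them. If the theorem is false, there are pairwise non-isomorphic reduced admissible structures $\xi_n$ such that $\xi_n$ satisfies none of the first $n$ equations.

By Lemma~\ref{finite-lem} we have $\|\Gamma_n\|\to\infty$. After passing to a subsequence, $\partial M$ is a growing torus, and therefore $N_n\to\infty$. Let $F$ be a component of one of the surfaces $\Sigma_j$ from Proposition~\ref{essential-prop}. With the orientations of Proposition~\ref{euler-prop}, all components of $\partial F$ represent the same class $c$. So, for all large $n$,
$$\det(\gamma_n,c)=-\chi(F)/|\partial F|.$$
It follows that $\gamma_n=k_nc+O(1)$ with $|k_n|\to\infty$. Since $\gamma_n$ and $c$ cross the grid lines in the same direction, $k_n$ is positive. Thus infinitely many $\xi_n$ satisfy the equation~\eqref{line-eq} of $F$, a contradiction.
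\end{proof}

\begin{proof}[Proof of Corollary~\ref{slopes-cor}]
The exterior of a non-trivial knot contains no essential disc, so $\chi(F_i)\leqslant0$. If $\chi(F_i)=0$, all solutions of~\eqref{line-eq} have the same slope. If $\chi(F_i)<0$, their slopes converge from above to the slope of $c_i$, and the divisibility of $\gamma$ is at most $-\chi(F_i)/|\partial F_i|$. A hyperbolic knot has no essential annulus, so only the second case occurs for it.
\end{proof}

\section{Rectangular diagrams and Dehn surgery}\label{appl-sec}

\begin{proof}[Proof of Theorem~\ref{link-thm}]
Suppose that $L$ has infinitely many non-destabilizable Legendrian representatives, and let $\xi_n$ be the complements of their standard neighborhoods. An isomorphism of two complements extends to a contactomorphism of $\mathbb S^3$, and then the links are Legendrian isotopic~\cite{eliashberg}. So, by Lemma~\ref{finite-lem} and the Bennequin inequality, we may assume that on each component $\tb$ is either constant or tends to $-\infty$, and that the latter occurs.

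On a component of the second kind, the Farey neighbors of the slope $\tb$ that have smaller norm are $\tb+1$ and $\infty$. A bypass leading to the first gives a destabilization~\cite{eh01}, and one leading to the second gives an overtwisted disc. So the corresponding torus is growing, and its limit slope is the meridian.

The boundary curves of $\cL$ are therefore meridians of bounded length. By Lemma~\ref{approx-lem}, so are those of $\Sigma_j$ for large $j$. Let $F$ be a component of $\Sigma_j$, which is essential by Proposition~\ref{essential-prop}. Every term in~\eqref{euler-eq} equals $\det(|\tb|\,\mu-\lambda,\mu)=1$, so $\chi(F)=-|\partial F|$. Capping $F$ off with meridian discs, we obtain an essential meridional torus, a contradiction.

The hypothesis also holds for the mirror image of $L$. A rectangular diagram with $n$ vertical edges defines Legendrian representatives of $L$ and of its mirror image, whose Thurston--Bennequin numbers add up to $-n$. If the diagram is non-simplifiable, both are non-destabilizable~\cite[Corollaries~1 and~3]{dp}. Hence $n$ is bounded.
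\end{proof}

\begin{proof}[Proof of Theorem~\ref{surgery-thm}]
Take a tight structure on the surgered manifold. Make the core of the surgery solid torus Legendrian, and stabilize it until the slope of its standard neighborhood is as close to $p/q$ as we wish. Every torus in $M$ is compressible in the surgered manifold, so Giroux torsion in $M$ would give an overtwisted disc. Thus the structure on $M$ is admissible.

Cut off bypasses that decrease the norm until the structure is reduced, and let $\gamma$ be the final class. At each step there are two dividing curves, and the slope is replaced by a Farey neighbor. The angle between Farey neighbors of norms $k<l$ is $O(1/kl)$, and $1/kl\leqslant1/k-1/l$. So the final slope is within $O(1/\|\gamma\|)$ of the initial one. By Theorem~\ref{main-thm}, it is also within $O(1/\|\gamma\|)$ of the slope of some $c_i$.

Since $p/q\notin U$, the norm $\|\gamma\|$ is bounded in terms of $K$ and $U$. Lemma~\ref{finite-lem} now provides the finite list. By~\cite[Theorem~2.3]{honda}, the solid torus has at most $|\det(\gamma,p\mu+q\lambda)|$ tight structures with the given dividing set. Summing over the list gives the bound.
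\end{proof}

Theorem~\ref{main-thm} restricts the lines on which reduced structures can lie, but does not say which lines are occupied. Deciding this for the standard contact structure and the meridional slope would determine exactly which knots have finitely many non-simplifiable rectangular diagrams.

\begin{thebibliography}{99}

\bibitem{bct} B.\,Burton, A.\,Coward, S.\,Tillmann. Computing closed essential surfaces in knot complements. arXiv:1212.1531.

\bibitem{cd} M.\,Chernavskikh, I.\,Dynnikov. Rectangular diagrams of foliations. arXiv:2508.07732.

\bibitem{cgh} V.\,Colin, E.\,Giroux, K.\,Honda. Finitude homotopique et isotopique des structures de contact tendues. \emph{Publ. Math. IH\'ES} {\bf109} (2009), 245--293.

\bibitem{cm} J.\,Conway, H.\,Min. Classification of tight contact structures on surgeries on the figure-eight knot. \emph{Geom. Topol.} {\bf24} (2020), 1457--1517.

\bibitem{cgls} M.\,Culler, C.\,Gordon, J.\,Luecke, P.\,Shalen. Dehn surgery on knots. \emph{Ann. of Math.} {\bf125} (1987), 237--300.

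\bibitem{dyn} I.\,Dynnikov. Arc-presentations of links: monotonic simplification. \emph{Fund. Math.} {\bf190} (2006), 29--76.

\bibitem{dp} I.\,Dynnikov, M.\,Prasolov. Bypasses for rectangular diagrams. A proof of the Jones conjecture and related questions. \emph{Trans. Moscow Math. Soc.} (2013), 97--144.

\bibitem{eliashberg} Ya.\,Eliashberg. Contact 3-manifolds twenty years since J.\,Martinet's work. \emph{Ann. Inst. Fourier} {\bf42} (1992), 165--192.

\bibitem{eh01} J.\,Etnyre, K.\,Honda. Knots and contact geometry I: torus knots and the figure eight knot. \emph{J. Symplectic Geom.} {\bf1} (2001), 63--120.

\bibitem{eh05} J.\,Etnyre, K.\,Honda. Cabling and transverse simplicity. \emph{Ann. of Math.} {\bf162} (2005), 1305--1333.

\bibitem{elt} J.\,Etnyre, D.\,LaFountain, B.\,Tosun. Legendrian and transverse cables of positive torus knots. \emph{Geom. Topol.} {\bf16} (2012), 1639--1689.

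\bibitem{fo} W.\,Floyd, U.\,Oertel. Incompressible surfaces via branched surfaces. \emph{Topology} {\bf23} (1984), 117--125.

\bibitem{giroux91} E.\,Giroux. Convexit\'e en topologie de contact. \emph{Comment. Math. Helv.} {\bf66} (1991), 637--677.

\bibitem{giroux00} E.\,Giroux. Structures de contact en dimension trois et bifurcations des feuilletages de surfaces. \emph{Invent. Math.} {\bf141} (2000), 615--689.

\bibitem{ht} A.\,Hatcher, W.\,Thurston. Incompressible surfaces in 2-bridge knot complements. \emph{Invent. Math.} {\bf79} (1985), 225--246.

\bibitem{honda} K.\,Honda. On the classification of tight contact structures I. \emph{Geom. Topol.} {\bf4} (2000), 309--368.

\bibitem{hk} C.-S.\,Hsueh, M.\,Kegel. Monotone simplification of grid diagrams. arXiv:2612.09626.

\bibitem{lackenby} M.\,Lackenby. The crossing number of composite knots. \emph{J. Topol.} {\bf2} (2009), 747--768.

\bibitem{li1} T.\,Li. Heegaard surfaces and measured laminations, I: the Waldhausen conjecture. \emph{Invent. Math.} {\bf167} (2007), 135--177; arXiv:math/0408198.

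\bibitem{li2} T.\,Li. Heegaard surfaces and measured laminations, II: non-Haken 3-manifolds. \emph{J. Amer. Math. Soc.} {\bf19} (2006), 625--657; arXiv:math/0408199.

\bibitem{ms} J.\,Morgan, P.\,Shalen. Degenerations of hyperbolic structures, II: measured laminations in 3-manifolds. \emph{Ann. of Math.} {\bf127} (1988), 403--456.

\end{thebibliography}

\end{document}
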